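\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\def\T{{\mathcal T}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\V{{\mathcal V}}
\def\L{{\mathrm L}}
\def\S{{\mathrm S}}
\def\Mod{{\mathrm{Mod}}}
\def\Def{{\mathrm{Def}}}
\def\Md{{\mathrm M}_d}
\def\Sym{{\mathfrak S}}

\title{The failure of Thurston rigidity in families of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thurston proved that a postcritically finite rational map, other than a flexible Latt\`es map, is determined by its combinatorial class. When some critical orbits are left free, the marked rational maps in a combinatorial class form a variety of positive dimension, which is a quotient of Epstein's deformation space. Hironaka and Koch showed that the deformation space can be disconnected, but in their example the quotient is connected. We prove that the quotient itself can be disconnected, in every positive dimension. Thus topology does not determine the irreducible family to which a rational map belongs. Our examples are families of Newton maps defined by critical orbit relations alone. A single combinatorial class of degree $d$ can consist of $2^{d-O(\sqrt d)}$ disjoint curves in moduli space, and marking finitely many further postcritical points does not tell these curves apart.
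\end{abstract}

\maketitle

\section{Introduction}

\noindent A rational map $f:\P^1\to\P^1$ of degree $d\geq 2$ is \emph{postcritically finite} if every critical point has a finite orbit. Two such maps are \emph{combinatorially equivalent} if they are topologically conjugate up to isotopy relative to their postcritical sets. The uniqueness half of Thurston's theorem says that this topological relation remembers the holomorphic map.

\begin{theorem}[W. Thurston, \cite{DH}]\label{thurston}
Combinatorially equivalent postcritically finite rational maps which are not flexible Latt\`es maps are conjugate by a M\"obius transformation.
\end{theorem}

\noindent Imposing relations on only some of the critical orbits defines a subvariety of positive dimension in the moduli space $\Md$ of rational maps of degree $d$. It is a basic problem to find the components of such a variety. The best known case is Milnor's question \cite{Mil} about the curve $\mathrm{Per}_n(0)$ of quadratic maps with a critical point of period $n$. Combinatorial equivalence still makes sense for these maps, and it is constant in connected families. The analogue of Theorem~\ref{thurston} would say that it is a complete invariant of the family. This would turn every irreducibility question of this kind into a question about mapping class groups. In this article we show that the analogue is false.

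\subsection{The deformation space}
Let $A\subseteq B$ be finite subsets of $\P^1$ with $|A|\geq 3$, such that $B$ contains $f(A)$ and the critical values of $f$. There are two maps between the Teichm\"uller spaces $\T_B$ and $\T_A$: the pullback map $\sigma_f$ and the forgetful map $\sigma_A^B$. Epstein's \emph{deformation space} is the set
\[
\Def_B^A(f):=\{\tau\in\T_B\;|\;\sigma_f(\tau)=\sigma_A^B(\tau)\}.
\]

\begin{theorem}[A. Epstein, \cite{Ep}]\label{epstein}
If $f$ is not a flexible Latt\`es map, then $\Def_B^A(f)$ is a complex submanifold of $\T_B$ of dimension $|B-A|$.
\end{theorem}

\noindent The group $\S_f$ of special liftable mapping classes acts on $\Def_B^A(f)$. The quotient
\[
\V_B^A(f):=\Def_B^A(f)/\S_f
\]
is the space of marked rational maps that are combinatorially equivalent to $f:(\P^1,A)\to(\P^1,B)$; see Section~\ref{prelims} for definitions. \emph{Thurston rigidity in families} is the assertion that $\V_B^A(f)$ is connected.

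This would follow if $\Def_B^A(f)$ were always connected. Hironaka and Koch \cite{HK} found that for a quadratic map with a critical $4$-cycle it has infinitely many components, and Firsova, Kahn and Selinger \cite{FKS} independently found non-contractible deformation spaces. In the example of \cite{HK}, however, the components are permuted transitively by $\S_f$, and they all describe the same curve of rational maps. Both papers leave open whether $\V_B^A(f)$ can be disconnected.

The question is part of the comparison, begun by Rees \cite{Rees}, between varieties of rational maps and the spaces of branched coverings that contain them. Bartholdi \cite{Bar} proved that the space of bicritical branched coverings with a critical point of period $n$ is connected. He conjectured that the inclusion of the rational maps in this space is a homotopy equivalence in a range of dimensions, which would answer Milnor's question.

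\subsection{A family of Newton maps}
Fix positive integers $k=(k_1,\dots,k_s)$ and $l=(l_1,\dots,l_m)$ with
\[
m\geq 1,\qquad l_1+\dots+l_m=s-1,\qquad\text{and set}\qquad d:=1+k_1+\dots+k_s.
\]
We say that a polynomial $g$ has \emph{type $(k,l)$} if its zeros $q_1,\dots,q_s$ have multiplicities $k_1,\dots,k_s$, and the remaining zeros $c_1,\dots,c_m$ of $g'$ have multiplicities $l_1,\dots,l_m$. Let $p$ be a polynomial of degree $d$ with simple roots $x_1,\dots,x_d$, such that $p'$ has type $(k,l)$. Its Newton map satisfies
\[
N_p(z)=z-\frac{p(z)}{p'(z)},\qquad N_p'=\frac{p\,p''}{(p')^2}.
\]
Put $v_i:=N_p(c_i)$. We define $\N(k,l)\subseteq \Md$ to be the set of conjugacy classes $\langle N_p\rangle$ for which the points $x_1,\dots,x_d,v_1,\dots,v_m$ are distinct. Such a map has the portrait
\[
x_i\overset{2}{\longmapsto}x_i,\qquad q_j\overset{k_j}{\longmapsto}\infty\longmapsto\infty,\qquad c_i\overset{l_i+1}{\longmapsto}v_i,
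\]
where the labels are local degrees. Conversely, every rational map of degree $d$ with this portrait belongs to $\N(k,l)$, by Lemma~\ref{newton}. So $\N(k,l)$ is defined by critical orbit relations, and it has $m$ free critical values. We assume that
\begin{equation}\label{hyp}
\text{some $k_j$ equals $2$}\qquad\text{and}\qquad s+m\leq d+2 .
\end{equation}
The inequality is automatic when $m=1$. For $\langle f\rangle\in\N(k,l)$ we take
\[
A:=\{x_1,\dots,x_d,\infty\},\qquad B:=A\cup\{v_1,\dots,v_m\}.
\]
Then $B$ is exactly the set of critical values of $f$, and $\Def_B^A(f)$ has dimension $m$.

\begin{theorem}[Main Theorem]\label{main}
Assume \eqref{hyp}. The set $\N(k,l)$ is nonempty, and for $\langle f\rangle\in\N(k,l)$ it is exactly the set of conjugacy classes of rational maps combinatorially equivalent to $f:(\P^1,A)\to(\P^1,B)$. On the other hand:
\begin{enumerate}
\item If $m=1$, the connected components of $\N(k,l)$ are irreducible curves. They are in bijection with the arrangements of the numbers $k_1,\dots,k_s$ around an oriented circle.
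\item If the $k_j$ are distinct, the $l_i$ are even, and $s\equiv 3 \pmod 4$, then $\N(k,l)$ is the disjoint union of two nonempty open sets, which are exchanged by complex conjugation.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every $m\geq 1$ and every $d\geq 2m^2+7m+7$, there is a rational map $f$ of degree $d$ such that $\V_B^A(f)$ has dimension $m$ and is disconnected. Its image in $\Md$ is disconnected as well. For $m=1$ this holds for every $d\geq 7$, and $f$ can be chosen so that both spaces have at least $2^{d-O(\sqrt d)}$ components.
\end{corollary}

\begin{example}
The polynomials
\[
g_1=(z^2-1)^2(2z^2+1),\qquad g_2=(3z^2+15z+50)^2(3z^2-12z+20)
\]
have derivatives $12z^3(z^2-1)$ and $54z^3(3z^2+15z+50)$. So both have type $k=(2,2,1,1)$, $l=(3)$. Only the first is even. The Newton maps of $\int g_1+t$ and of $\int g_2+t$, with $t$ outside a finite set, trace out two disjoint curves in $\mathrm M_7$. All the maps on the two curves are combinatorially equivalent.
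\end{example}

One might hope to separate the components by following the free critical orbits for longer. This does not help. Call $f$ \emph{generic} if the points $f^j(v_i)$, for $j\geq0$ and $1\leq i\leq m$, are pairwise distinct. For $r\geq 0$, let
\[
A_r:=A\cup\{f^j(v_i)\;|\;0\leq j<r,\ 1\leq i\leq m\},\qquad B_r:=A_{r+1}.
\]

\begin{theorem}\label{deep}
Assume \eqref{hyp}. For every $r$, any two generic maps in $\N(k,l)$ are combinatorially equivalent as maps $(\P^1,A_r)\to(\P^1,B_r)$. Each curve in Theorem~\ref{main}(1), and each of the two sets in Theorem~\ref{main}(2), contains generic maps. In particular, the lower bounds of Corollary~\ref{cor} hold for $\V_{B_r}^{A_r}(f)$, with $f$ generic and $r$ arbitrary.
\end{theorem}

\noindent The proof of Theorem~\ref{main} sets a holomorphic fact against a topological one. A rational map with $d$ critical fixed points has an associated polynomial $p$, and the discrete invariants of $p'$ are constant in holomorphic families. A branched covering with the same portrait has no such polynomial. We show that the coverings with this portrait form a single Hurwitz class, and that every twist about $A$ can be undone by pushing the free critical values around the sphere.

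\begin{remark}
Several ingredients come from earlier work. Bartholdi \cite{Bar} used lifts of point pushes to undo twists in the bicritical case. For $m=1$, the polynomials $p'$ are the Shabat polynomials of trees of diameter four, whose classification is classical \cite{LZ}. The sign in Theorem~\ref{main}(2) extends the Galois invariant of these trees due to Kochetkov and Zapponi \cite{Zap}. The corresponding splitting into two components appears in the work of Chen, Gendron, Prado and Tahar \cite{CGPT} on differentials with prescribed residues. Polynomials with prescribed critical multiplicities were studied by Salter \cite{Sal}. What is new is that these invariants separate dynamical families which are topologically the same.

Our Newton maps are not bicritical, so they do not contradict Bartholdi's conjecture. They show that it has no extension to arbitrary portraits, even at the level of connected components.
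\end{remark}

\noindent{\bf Outline.} Section~\ref{prelims} collects definitions and elementary facts about Newton maps. Section~\ref{covers} contains the topological part of the argument. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{proof}. In Section~\ref{further} we prove Theorem~\ref{deep}, and we give an invariant which separates infinitely many components of $\Def_B^A(f)$. We also show that $\V_B^A(f)$ can be disconnected for a quadratic polynomial, if $A$ may contain points that are not postcritical. Appendix~\ref{app} recalls how twists lift under branched coverings.

\section{Preliminaries}\label{prelims}

\noindent All homeomorphisms and branched coverings preserve orientation.

\subsection{Combinatorial equivalence}
Let $f:(\P^1,A)\to(\P^1,B)$ and $\tilde f:(\P^1,\tilde A)\to(\P^1,\tilde B)$ be branched coverings, with marked sets as in the introduction. A \emph{combinatorial equivalence} is a pair of homeomorphisms $(\phi,\psi)$ such that
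\[
\phi\circ f=\tilde f\circ\psi,\qquad \phi(A)=\tilde A,\qquad \phi(B)=\tilde B,
\]
and such that $\phi$ and $\psi$ agree on $A$ and are isotopic relative to $A$.

A point $\tau\in\T_B$ is represented by a homeomorphism $\phi:\P^1\to\P^1$, up to isotopy relative to $B$ and postcomposition with M\"obius transformations. By uniformization, $\phi\circ f=F\circ\psi$ for a rational map $F$ and a homeomorphism $\psi$. By definition, $\sigma_f(\tau)$ is the class of $\psi$ in $\T_A$, and $\sigma_A^B(\tau)$ is the class of $\phi$ in $\T_A$. Hence $\tau\in\Def_B^A(f)$ if and only if $\psi$ can be normalized so that $(\phi,\psi)$ is a combinatorial equivalence from $f$ to $F$. This defines a map
\[
\Theta:\Def_B^A(f)\to\Md,\qquad \tau\mapsto\langle F\rangle .
\]
Its image consists of the classes of all rational maps combinatorially equivalent to $f$.

\subsection{The special liftables}
We use the notation of \cite{HK}. Let $\Mod_B$ be the pure mapping class group of $(\P^1,B)$, so that $\M_B=\T_B/\Mod_B$ is the moduli space. Let $\Phi_A^B:\Mod_B\to\Mod_A$ be the forgetful homomorphism. A class $[h]$ lies in the subgroup $\L_f\subseteq\Mod_B$ of \emph{liftables} if $h\circ f=f\circ h'$ for a homeomorphism $h'$ that fixes $A$ pointwise, and then we put $\Phi_f([h]):=[h']\in\Mod_A$. The \emph{special liftables} are
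\[
\S_f:=\{g\in\L_f\;|\;\Phi_f(g)=\Phi_A^B(g)\}.
\]
They preserve $\Def_B^A(f)$ by \cite[Proposition 2.1]{HK}.

We will use two standard facts about isotopies.
\begin{itemize}
\item[(I1)] An isotopy of the identity relative to $B$ lifts under $f$ to an isotopy of the identity relative to $f^{-1}(B)$.
\item[(I2)] Suppose that $\phi$ and $\psi$ agree on $A\cup\{b\}$, and that they are joined by an isotopy relative to $A$ in which the track of $b$ is null-homotopic in $\P^1-\phi(A)$. Then they are isotopic relative to $A\cup\{b\}$.
\end{itemize}
The second follows from the fibration behind the Birman exact sequence \cite[Chapter 4]{FM}.

\subsection{Permutations}
Fix a base point on the sphere, and join it to a finite set of branch points by arcs that are otherwise disjoint, listed in cyclic order. The Riemann existence theorem \cite[Chapter 1]{LZ} identifies connected coverings of degree $n$ branched over this set with tuples in the symmetric group $\Sym_n$, up to simultaneous conjugation. The tuples are those with product $1$ which generate a transitive subgroup. The cycles of an entry correspond to the preimages of its branch point. In the next lemma a $1$-cycle means the identity.

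\begin{lemma}\label{perm}
Let $k_1,\dots,k_s\geq 1$ have sum $n$, and let $l_1,\dots,l_m\geq 0$ have sum $s-1$. There are $\sigma,\rho_1,\dots,\rho_m\in\Sym_n$ such that $\sigma$ has cycle type $k$, each $\rho_i$ is an $(l_i+1)$-cycle, and $\sigma\rho_1\cdots\rho_m$ is an $n$-cycle.
\end{lemma}

\begin{proof}
Take any $\sigma$ of cycle type $k$, and choose one symbol $a_j$ from each of its $s$ cycles. If $\rho=(a_1\,\cdots\,a_s)$, then $\sigma\rho$ is an $n$-cycle. Now factor $\rho$ as $(a_1\,\cdots\,a_{l_1+1})(a_{l_1+1}\,\cdots\,a_{l_1+l_2+1})\cdots$.
\end{proof}

\noindent Return to the data $(k,l)$ of the introduction, with $n=d-1$. Place $\sigma$ over $0$, the $\rho_i$ over any distinct nonzero numbers, and the inverse of their product over $\infty$. The covering has genus zero by the Riemann--Hurwitz formula, and it is totally ramified over $\infty$. Therefore \emph{there is a polynomial $g$ of type $(k,l)$ for which $g(c_1),\dots,g(c_m)$ are any prescribed distinct nonzero numbers.}

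\subsection{Newton maps}
Call two polynomials \emph{affinely equivalent} if they differ by an affine change of variable and a nonzero constant factor. The first part of the next lemma is well known; see \cite{Head}.

\begin{lemma}\label{newton}
Let $d\geq 2$.
\begin{enumerate}
\item If a rational map $F$ of degree $d$ fixes $\infty$ and has $d$ critical fixed points $x_1,\dots,x_d\in\C$, then $F=N_p$ with $p=\prod(z-x_i)$.
\item Let $p$ and $p_\nu$ be monic of degree $d$ with simple roots. The class $\langle N_p\rangle$ determines $p$ up to affine equivalence. If $\langle N_{p_\nu}\rangle\to\langle N_p\rangle$ in $\Md$, then there are monic polynomials affinely equivalent to the $p_\nu$ which converge to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) All $d+1$ fixed points of $F$ are simple. So $1/(z-F(z))$ vanishes at $\infty$, and its only poles are simple poles at the $x_i$, with residue $1$. It therefore equals $p'/p$.

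(2) The point $\infty$ is the only non-critical fixed point of $N_p$, and the other fixed points are the roots of $p$. This proves the first claim. The projection from the space of rational maps to $\Md$ is open, so we can choose conjugates $F_\nu$ of $N_{p_\nu}$ that converge to $N_p$. The non-critical fixed point of $F_\nu$ tends to $\infty$. After conjugating by M\"obius transformations that tend to the identity, we may assume that it equals $\infty$. The other fixed points converge to the roots of $p$, and we apply (1).
\end{proof}

\begin{lemma}\label{line}
Let $g$ have type $(k,l)$, with distinct values $g(c_i)$. Let $G'=g$ and $f_t:=N_{G+t}$. Then $\langle f_t\rangle\in\N(k,l)$ for all but finitely many $t\in\C$. If the $g(c_i)$ all have the same modulus, then $f_t$ is generic for all but countably many $t$.
\end{lemma}

\begin{proof}
The roots of $G+t$ are simple unless $t=-G(q_j)$ for some $j$. The free critical values
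\[
v_i(t)=c_i-\frac{G(c_i)+t}{g(c_i)}
\]
are affine functions of $t$ with distinct nonzero slopes. Also $G(v_i(t))+t$ has degree $d$ in $t$. So, with finitely many exceptions, the $v_i(t)$ are distinct and are not roots of $G+t$.

If $z(t)$ is a rational function with $z(t)\sim at$ as $t\to\infty$, where $a\neq0$, then $f_t(z(t))\sim(1-1/d)at$. Hence
\[
f_t^j(v_i(t))\sim-(1-1/d)^j\,t/g(c_i).
\]
If the $g(c_i)$ are distinct and have equal moduli, these rational functions of $t$ are pairwise distinct. Any two of them agree at only finitely many $t$.
\end{proof}

\noindent In particular $\N(k,l)$ is nonempty, and it contains generic maps.

\section{Covers and twists}\label{covers}

\noindent In this section we forget the dynamics and regard the domain and range as different spheres. We assume \eqref{hyp} throughout. Note that $s\geq2$, so $d\geq 4$.

\subsection{Covers of type $(k,l)$}
A \emph{cover of type $(k,l)$} is a branched covering $F:\P^1\to\P^1$ of degree $d$, with labeled points $c_1,\dots,c_m$, such that:
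\begin{itemize}
\item $F$ fixes $\infty$ with local degree $1$, and its other poles have local degrees $k_1,\dots,k_s$;
\item the critical points that are not poles are the $c_i$, of local degree $l_i+1$, together with a set $X$ of $d$ simple critical points;
\item these $m+d$ critical points have distinct images.
\end{itemize}
We write $v_i:=F(c_i)$ and $Y:=F(X)$. By Lemma~\ref{newton}, $\N(k,l)$ consists of the classes of the rational covers of type $(k,l)$ that fix $X$ pointwise.

Two such covers $F$ and $\tilde F$ are \emph{Hurwitz equivalent} if $\phi\circ F=\tilde F\circ\psi$ for homeomorphisms $\phi$ and $\psi$ that fix $\infty$, with $\phi(v_i)=\tilde v_i$ for all $i$. It follows that $\phi(Y)=\tilde Y$ and $\psi(X)=\tilde X$.

\begin{proposition}\label{hurwitz}
Any two covers of type $(k,l)$ are Hurwitz equivalent.
\end{proposition}

\begin{proof}
By uniformization it is enough to consider rational covers. These have the form $P/Q$, where $Q=\prod(z-q_j)^{k_j}$ and $\deg P=d$.

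Let $Z$ be the space of ordered tuples $(q_1,\dots,q_s,c_1,\dots,c_m)$ of distinct points of $\C$. Over each point of $Z$, consider the vector space of polynomials $P$ of degree at most $d$ such that
\begin{equation}\label{linear}
(P/Q)^{(r)}(c_i)=0\qquad(1\leq i\leq m,\ 1\leq r\leq l_i).
\end{equation}
We have $Q(c_i)\neq0$ and $\sum(l_i+1)=s-1+m\leq d+1$. By Hermite interpolation, the jets of $P/Q$ of order $l_i$ at the points $c_i$ can be prescribed arbitrarily. So the linear conditions \eqref{linear} are independent at every point of $Z$. They define a vector bundle over $Z$, whose total space $E$ is smooth and irreducible.

Let $H\subseteq E$ be the set where $P/Q$ is a cover of type $(k,l)$ with labeled points $c_i$. It is defined by the following conditions: $\deg P=d$; $P(q_j)\neq 0$ for all $j$; the numerator of $(P/Q)'$, divided by $\prod(z-c_i)^{l_i}$, has simple roots different from the $c_i$; and the $m+d$ finite critical values are distinct. Thus $H$ is Zariski open in $E$, and so it is path connected.

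Along a path $F_t$ in $H$, neither the critical values nor the poles collide. Choose an isotopy $\phi_t$ of the identity which fixes $\infty$ and follows the critical values. It lifts to an isotopy $\psi_t$ of the identity with $\phi_t\circ F_0=F_t\circ\psi_t$. By continuity $\psi_t(\infty)=\infty$, so $(\phi_1,\psi_1)$ is a Hurwitz equivalence.
\end{proof}

\subsection{Two models}
By Proposition~\ref{hurwitz}, we may verify a topological property of these covers on any convenient example. We use two.

For the first, let $\tau_i:=(i\ \ i{+}1)\in\Sym_d$, with symbols taken modulo $d$. The product $\tau_1\cdots\tau_d$ fixes $1$ and is a $(d-1)$-cycle on the other symbols. By Lemma~\ref{perm}, there are permutations $\sigma,\rho_1,\dots,\rho_m$ of $\{2,\dots,d\}$, of the cycle types given there, such that the tuple
\begin{equation}\label{model}
(\tau_1,\dots,\tau_d,\sigma,\rho_1,\dots,\rho_m)
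\end{equation}
has product $1$. It is transitive, and the covering has genus zero because $d+(d-1-s)+(s-1)=2d-2$. Place $\sigma$ over $\infty$, and let $\infty$ in the domain be the pole corresponding to the symbol $1$. We obtain a cover of type $(k,l)$. The tuple \eqref{model} makes sense for all $d\geq 2$, and also when some $l_i$ is zero.

The second model describes a collision of $v_1$ with a point of $Y$ in which a small piece of the domain breaks off.

\begin{lemma}\label{disk}
Let $F$ be a cover of type $(k,l)$, and let $\kappa\in\{1,2\}$ be one of the numbers $k_j$. There is a closed disk $D\subseteq\C$ with the following properties.
\begin{enumerate}
\item The only critical values in $D$ are $v_1$ and one point of $Y$, and both are interior.
\item The preimage of $D$ consists of disks mapped homeomorphically and of one annulus $\Omega$. The boundary curves $\gamma_1$ and $\gamma_2$ of $\Omega$ map with degrees $1$ and $l_1$.
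\item The component $\Delta$ of $\P^1-\Omega$ bounded by $\gamma_1$ contains exactly $\kappa-1$ points of $X$ and exactly one pole. This pole has order $\kappa$, and it is not $\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to find one cover with such a disk. Delete one entry $\kappa$ from $k$, and replace $l_1$ by $l_1-1$. For these data, \eqref{model} gives a tuple $(\tau_1,\dots,\tau_{d-\kappa},\sigma,\rho_1,\dots,\rho_m)$ in $\Sym_{d-\kappa}\subseteq\Sym_d$, in which $\rho_1$ is an $l_1$-cycle. Let $a$ be a symbol of this cycle; if $l_1=1$, let $a$ be any symbol at most $d-\kappa$. Put $\tau:=(a\ \ d)$ and $\theta:=(d{-}1\ \ d)$, and consider
\[
\begin{array}{ll}
(\tau_1,\dots,\tau_{d-1},\ \sigma,\ \tau,\ \tau\rho_1,\ \rho_2,\dots,\rho_m)&\text{if }\kappa=1,\\[3pt]
(\tau_1,\dots,\tau_{d-2},\ \theta,\ \theta\sigma,\ \tau,\ \tau\rho_1,\ \rho_2,\dots,\rho_m)&\text{if }\kappa=2.
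\end{array}
\]
This tuple is transitive and has product $1$, and $\tau\rho_1$ is an $(l_1+1)$-cycle. Place $\sigma$, respectively $\theta\sigma$, over $\infty$, and again let the symbol $1$ give the point $\infty$ of the domain. We obtain a cover of type $(k,l)$.

Let $D$ be a thin neighborhood of the two arcs leading to the consecutive branch points with monodromies $\tau$ and $\tau\rho_1$. These permutations generate a group with a single nontrivial orbit, of size $l_1+1$. The corresponding component $\Omega$ over $D$ has Euler characteristic $(l_1+1)-l_1-1=0$. The monodromy around $\partial D$ is $\rho_1$. It splits the orbit into the fixed symbol $d$, which gives $\gamma_1$, and a cycle of length $l_1$, which gives $\gamma_2$.

The last $\kappa$ symbols form an orbit of the remaining entries, so they give a component over the complement of $D$. If $\kappa=1$, this component is a disk containing a simple pole and no critical point, and it is $\Delta$. If $\kappa=2$, it is an annulus containing a double pole and one point of $X$. One of its boundary curves is $\gamma_1$. The other corresponds to the symbol $d-1$, and bounds a disk mapped homeomorphically onto $D$. The union of the annulus and this disk is $\Delta$.
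\end{proof}

\noindent Write $T_\gamma$ for the Dehn twist about a curve $\gamma$. By Lemma~\ref{dehn}, the homeomorphism
\begin{equation}\label{push}
h_D:=T_{\partial D}^{\,l_1}
\end{equation}
has a lift which is the product of $T_{\gamma_2}$, of $T_{\gamma_1}^{l_1}$, and of twists about disks that contain no pole and no point of $X$. Observe that $h_D$ is isotopic to the identity relative to $Y\cup\{\infty\}$, since $D$ contains only one point of this set.

\subsection{Undoing twists}
We can now prove the main topological statement.

\begin{proposition}\label{twist}
Let $F$ be a cover of type $(k,l)$, and let $\chi$ be a homeomorphism fixing $X\cup\{\infty\}$ pointwise. There are homeomorphisms $h$ and $h'$ with $h\circ F=F\circ h'$, such that
\begin{itemize}
\item $h$ fixes every critical value and is isotopic to the identity relative to $Y\cup\{\infty\}$;
\item $h'$ is isotopic to $\chi$ relative to $X\cup\{\infty\}$.
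\end{itemize}
\end{proposition}

\begin{proof}
Let $\Gamma_X$ be the group of isotopy classes of homeomorphisms that fix $\infty$ and preserve the set $X$, and define $\Gamma_Y$ in the same way. The group $\Gamma_X$ is a quotient of the braid group on $d$ strands. It is generated by the half twists about any chain of $d-1$ arcs that forms an embedded path through $X$ in $\C$. Its pure subgroup is the normal closure of the square of any one half twist \cite[Chapter 9]{FM}.

Let $\mathcal G$ be the group of pairs of homeomorphisms $(h,h')$ such that $h\circ F=F\circ h'$, both maps fix $\infty$, and $h$ preserves $Y$ and fixes each $v_i$. Then $h'$ preserves $X$. So there are homomorphisms
\[
\alpha:\mathcal G\to\Gamma_X,\quad (h,h')\mapsto[h'],\qquad\qquad \beta:\mathcal G\to\Gamma_Y,\quad(h,h')\mapsto[h].
\]
We must show that $\alpha(\ker\beta)$ contains the pure subgroup of $\Gamma_X$.

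We first claim that $\alpha$ is surjective. This property is invariant under Hurwitz equivalence, so we may use the model \eqref{model}. Let $y_i$ be the branch point with monodromy $\tau_i$, and let $x_i\in X$ lie above it. For $1\leq i<d$, join $y_i$ to $y_{i+1}$ by an arc $e_i$ in the sector between their two arcs to the base point. The $e_i$ have disjoint interiors. The transpositions $\tau_i$ and $\tau_{i+1}$ share exactly one symbol. By Lemma~\ref{half}, the cube of the half twist about $e_i$ has a lift whose class in $\Gamma_X$ is the half twist about an arc $e_i'$. This arc joins $x_i$ to $x_{i+1}$ and maps homeomorphically onto $e_i$. The arcs $e_i'$ form an embedded path through $X$, and the claim follows.

It follows that $\alpha(\ker\beta)$ is a normal subgroup of $\Gamma_X$. Now apply Lemma~\ref{disk} with $\kappa=2$. The map $h_D$ of \eqref{push}, together with its lift, is an element of $\ker\beta$. The curve $\gamma_1$ bounds a disk in $\C$ containing only one point of $X$, so the class of the lift is $[T_{\gamma_2}]$. The curve $\gamma_2$ bounds the disk $\Delta\cup\Omega\subseteq\C$, which contains exactly two points of $X$. So $[T_{\gamma_2}]$ is the square of a half twist, and its normal closure is the pure subgroup.
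\end{proof}

\noindent For $\langle f\rangle\in\N(k,l)$, the proposition says that $\Phi_f(\L_f\cap\ker\Phi_A^B)=\Mod_A$.

\section{The proof of Theorem~\ref{main}}\label{proof}

\subsection{One combinatorial class}
Let $f$ and $\tilde f$ be covers of type $(k,l)$ which fix $X$ and $\tilde X$ pointwise. Here $X=Y$, $A=X\cup\{\infty\}$, and $B$ is the set of critical values; likewise for $\tilde f$. Proposition~\ref{hurwitz} gives a Hurwitz equivalence $\phi\circ f=\tilde f\circ\psi$. For $x\in X$, the point $\psi(x)$ is the unique critical point of $\tilde f$ above $\phi(x)$. Since $\phi(x)\in\tilde X$ is itself such a point, $\psi(x)=\phi(x)$. Thus $\chi:=\psi^{-1}\circ\phi$ fixes $A$ pointwise.

Take $h$ and $h'$ from Proposition~\ref{twist}. Then
\[
(\phi\circ h)\circ f=\tilde f\circ(\psi\circ h'),
\]
and both $\phi\circ h$ and $\psi\circ h'$ are isotopic to $\phi$ relative to $A$. This is a combinatorial equivalence, and it takes $v_i$ to $\tilde v_i$. In particular, any two maps in $\N(k,l)$ are combinatorially equivalent.

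Conversely, let $(\phi,\psi)$ be a combinatorial equivalence from $f$ to a rational map $F$. Conjugate $F$ so that $\phi(\infty)=\infty$. Then $F$ is a cover of type $(k,l)$ which fixes $\phi(X)$ pointwise. By Lemma~\ref{newton},
\begin{equation}\label{theta}
F=N_p\qquad\text{with}\qquad p=\prod_{x\in X}(z-\phi(x)),
\end{equation}
and $\langle F\rangle\in\N(k,l)$. Together with Lemma~\ref{line}, this proves the first assertion of Theorem~\ref{main}.

\subsection{One free critical point}
Let $m=1$, and put $n=d-1$. We classify the polynomials $g$ of type $(k,l)$ up to affine equivalence. Scale $g$ so that $g(c_1)=1$. Its monodromies over $0$ and $1$ are a permutation $\sigma\in\Sym_n$ with $s$ cycles, of lengths $k_j$, and an $s$-cycle $\rho$. Since they generate a transitive group, every cycle of $\sigma$ meets the support of $\rho$. By counting, each meets it exactly once. Following $\rho$ therefore arranges the numbers $k_j$ around an oriented circle.

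This arrangement determines the pair $(\sigma,\rho)$ up to simultaneous conjugation. Every arrangement occurs, by the proof of Lemma~\ref{perm}. By the Riemann existence theorem, affine equivalence classes of polynomials of type $(k,l)$ are in bijection with the arrangements.

Assign to $\langle N_p\rangle\in\N(k,l)$ the arrangement of $p'$. This is well defined by Lemma~\ref{newton}(2). We claim that it is locally constant. By the same lemma, it is enough to consider polynomials $g_\nu\to g$ of type $(k,l)$. Their critical points $c_1$ converge. So we can replace them, preserving convergence, by affinely equivalent polynomials that are monic and have $c_1=0$ and $g(0)=1$. Each equivalence class contains at most $n$ polynomials normalized in this way, and there are finitely many classes. The normalized sequence is therefore eventually constant, which proves the claim.

Fix an arrangement, a polynomial $g$ realizing it, and a primitive $G$ of $g$. The points of $\N(k,l)$ with this arrangement are exactly the classes $\langle N_{G+t}\rangle$, where $t$ ranges over the complement of a finite set, by Lemma~\ref{line}. The map $t\mapsto\langle N_{G+t}\rangle$ is algebraic. It is finite-to-one, because only finitely many affine maps preserve the zeros of $g$. So its image is a connected irreducible curve. This proves (1).

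\subsection{Several free critical points}
Make the assumptions of (2), and let $g$ have type $(k,l)$. Since the $k_j$ are distinct, they label the zeros $q_j$ unambiguously. Put
\[
R(z):=\prod_j(z-q_j),\qquad J(z):=\prod_i(z-c_i)^{l_i/2},\qquad
\varepsilon(g):=\frac{\prod_{i<j}(q_i-q_j)}{\prod_j J(q_j)} .
\]
The numerator and denominator of $\varepsilon$ are invariant under translations, and both are homogeneous of degree $s(s-1)/2$. So $\varepsilon(g)$ depends only on the affine equivalence class of $g$. It is also continuous on the set of polynomials of type $(k,l)$. By Lemma~\ref{newton}(2), the formula $\langle N_p\rangle\mapsto\varepsilon(p')$ defines a continuous function on $\N(k,l)$.

With $n=d-1$, we have
\[
\frac{g'}{g}=\sum_j\frac{k_j}{z-q_j}=\frac{nJ^2}{R}.
\]
Taking residues gives $k_jR'(q_j)=nJ(q_j)^2$. Multiply these $s$ equations, and use
\[
\prod_j R'(q_j)=(-1)^{s(s-1)/2}\prod_{i<j}(q_i-q_j)^2 .
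\]
Since $s\equiv3\pmod 4$, the sign is $-1$, and we obtain
\[
\varepsilon(g)^2=-\frac{n^s}{k_1\cdots k_s}.
\]
So $\varepsilon$ takes at most two values on $\N(k,l)$, and they are nonzero and purely imaginary. Complex conjugation preserves $\N(k,l)$ and changes the sign of $\varepsilon$. As $\N(k,l)$ is nonempty, both values occur. This completes the proof of Theorem~\ref{main}.\qed

\subsection{The quotient of the deformation space}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\langle f\rangle\in\N(k,l)$. It has critical fixed points, so it is not a Latt\`es map, and $\V_B^A(f)$ has dimension $m$ by Theorem~\ref{epstein}. Formula \eqref{theta} shows that $\Theta(\tau)$ is a continuous function of the image of $\tau$ in $\M_A$. So $\Theta$ descends to a continuous surjection
\[
\V_B^A(f)\longrightarrow\N(k,l).
\]
It remains to choose $(k,l)$.

Take $l=(2,\dots,2)$ if $m$ is odd, and $l=(4,2,\dots,2)$ if $m$ is even. Then $s\equiv 3\pmod4$ and $s\leq 2m+3$. If $d\geq 2m^2+7m+7$, then $d-1\geq s(s+1)/2$. So we can take $k=(1,2,\dots,s-1,k_s)$ with $k_s\geq s$. Condition \eqref{hyp} holds, and Theorem~\ref{main}(2) applies.

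For $m=1$ and $d\geq7$, the numbers $k=(1,2,d-4)$ have two circular arrangements. For the asymptotic bound, note that there are $2^{d-4}$ sequences of positive integers which begin with $2$ and have sum $d-1$. At most $d$ of them give the same circular arrangement, and the number of partitions of $d-1$ is $e^{O(\sqrt d)}$. Hence some $k$ containing a $2$ has at least $2^{d-O(\sqrt d)}$ arrangements.
\end{proof}

\section{Further markings}\label{further}

\subsection{Longer critical orbits}
A combinatorial equivalence can always be extended one step along a free orbit.

\begin{lemma}\label{extend}
Let $(\phi,\psi)$ be a combinatorial equivalence from $f:(\P^1,A)\to(\P^1,B)$ to $\tilde f:(\P^1,\tilde A)\to(\P^1,\tilde B)$. Let $b\in B-A$ and $\tilde b:=\phi(b)$, and suppose that $f(b)\notin B$ and $\tilde f(\tilde b)\notin\tilde B$. Then there is a combinatorial equivalence for the marked sets $A\cup\{b\}$ and $B\cup\{f(b)\}$ which agrees with $\phi$ on $B$ and takes $f(b)$ to $\tilde f(\tilde b)$.
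\end{lemma}

\begin{proof}
Choose an isotopy from $\psi$ to $\phi$ relative to $A$. The track of $b$ is a path in $\P^1-\tilde A$ from $\psi(b)$ to $\tilde b$. Neither endpoint lies in the finite set $\tilde f^{-1}(\tilde B)$. So the track is homotopic in $\P^1-\tilde A$, with fixed endpoints, to a path $\delta$ that avoids this set.

Let $h_t$ be an isotopy of the identity relative to $\tilde B$ that drags $\tilde f(\psi(b))=\phi(f(b))$ along $\tilde f\circ\delta$. Its lift $h'_t$, given by (I1), drags $\psi(b)$ along $\delta$. Put $\phi_1:=h_1\circ\phi$ and $\psi_1:=h'_1\circ\psi$. Then
\[
\phi_1\circ f=\tilde f\circ\psi_1,\qquad \psi_1(b)=\tilde b=\phi_1(b),\qquad \phi_1(f(b))=\tilde f(\tilde b).
\]
Join $\psi_1$ to $\psi$, then to $\phi$, then to $\phi_1$, using the three isotopies above. The point $b$ runs backwards along $\delta$, then forwards along a homotopic path, and then stays fixed. By (I2), $\phi_1$ and $\psi_1$ are isotopic relative to $A\cup\{b\}$.
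\end{proof}

\begin{proof}[Proof of Theorem~\ref{deep}]
The free critical orbits of a generic map are infinite, so they avoid $A$. Start with the equivalence found in Section~\ref{proof}, and apply Lemma~\ref{extend} $mr$ times, each time at the last marked point of a free orbit. This proves the first assertion.

By Lemma~\ref{line}, each curve in Theorem~\ref{main}(1) contains generic maps. In case (2), one of the two sets contains a generic map by the same lemma, and the other contains its complex conjugate. Finally, an equivalence for $(A_r,B_r)$ is also one for $(A,B)$. So \eqref{theta} defines a continuous map $\V_{B_r}^{A_r}(f)\to\N(k,l)$, and its image meets each of these open and closed sets.
\end{proof}

\subsection{Components of the deformation space}
The phenomenon of \cite{HK} also occurs in our examples, in every dimension and above every component of the quotient.

\begin{proposition}
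Assume \eqref{hyp}, and suppose that some $k_j$ equals $1$. For $\langle f\rangle\in\N(k,l)$, every component of $\Def_B^A(f)$ has an infinite orbit under $\S_f$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{disk} with $\kappa=1$. Let $x$ be the point of $X$ in $\Omega$, and let $q$ be the simple pole in $\Delta$. For $\tau=[\phi]\in\T_B$, write $\phi\circ f=F\circ\psi$ with $F$ rational and $\psi(\infty)=\infty$, and put
\[
u(\tau):=\frac{\prod_{x'\in X-\{x\}}(\psi(x)-\psi(x'))}{\prod_j(\psi(x)-\psi(q_j))^{k_j}} .
\]
The numerator and denominator both have degree $d-1$, so $u$ does not depend on the normalization of $\psi$. It is continuous and nowhere zero. Since $\T_B$ is simply connected, $u$ has a continuous logarithm.

If $\tau\in\Def_B^A(f)$, then $F=N_p$ as in \eqref{theta}. The numerator of $u(\tau)$ is $p'(\psi(x))$ and the denominator is $p'(\psi(x))/d$. Thus $u=d$ on $\Def_B^A(f)$, and $\log u$ is constant on each component.

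Relative to $A\cup\{q_1,\dots,q_s\}$, the lift of $h_D$ is isotopic to $T_{\gamma_2}$, and $\gamma_2$ surrounds only the two marked points $x$ and $q$. So $h_D$ and its lift are both trivial in $\Mod_A$, which gives $[h_D]\in\S_f$. The twist $T_{\gamma_2}$ turns $\psi(x)-\psi(q)$ once around zero, and the other factors of $u$ do not wind. Hence $[h_D]$ changes $\log u$ by $\pm2\pi i$, and no nonzero power of it preserves a component.
\end{proof}

\subsection{A quadratic example}
If $A$ may contain points that are not postcritical, then rigidity fails already in degree two. In this example the components differ in their markings, and not in the underlying maps.

Let $f(z)=z^2+c$ with $|c|$ large. Let $x_1,x_2$ be its finite fixed points, and let $b_j:=f^j(0)$. Choose $w_1,w_2,w$ with $f(w_i)=-x_i$ and $f(w)=-b_2$. The points $\pm x_i$, $\pm w_i$, $\pm w$, $\pm b_1$, $\pm b_2$ and $b_3$ are distinct and nonzero. Put
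\[
A:=\{\infty,\pm x_1,\pm x_2,w_1,w_2,b_1,\pm b_2,w\},\qquad B:=A\cup\{b_3\}.
\]

\begin{proposition}
The curve $\V_B^A(f)$ is disconnected.
\end{proposition}

\begin{proof}
A point of $\Def_B^A(f)$ gives a quadratic polynomial with marked points satisfying the same relations. Normalize it to have the form $z^2+c$, and keep the same names for the points. This normalization is determined by the marked points, since $x_1$ and $-x_1$ have midpoint $0$ and $x_1+x_2=1$. So $w_1w_2/w$ is a continuous function on $\V_B^A(f)$. Using also $x_1x_2=c$, we find
\[
w_1^2w_2^2=(x_1+c)(x_2+c)=c^2+2c=-w^2 .
\]
Thus the function takes values in $\{\pm i\}$. To see that it takes both values, we construct an equivalence from $f$ to itself which fixes $B':=B-\{w\}$ pointwise and takes $w$ to $-w$. Put $A':=A-\{w\}$.

Choose an arc $e$ from $b_2$ to $b_3$, with interior disjoint from $B'$, whose lift $e'$ starting at $b_1$ ends at $-b_2$. This is possible because passing $e$ across the critical value $b_1$ changes the endpoint of the lift. After a small perturbation, $e'$ avoids $b_3$. Let $h_1$ and $h_2$ be the Dehn twists about the boundaries of thin neighborhoods of $e$ and $e'$.

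The twist $h_1$ is trivial relative to $A'$. It lifts to the product $h_1'$ of the twists about $e'$ and $-e'$, and the second of these is trivial relative to $A'$ because $-b_1\notin A'$. So $h_1'$ is isotopic to $h_2$ relative to $A'$. The preimage of $e'$ is an arc from $w$ through $0$ to $-w$, and it avoids $A'$. So $h_2$ has a lift $h_2'$ which is supported near this arc, exchanges $w$ and $-w$, and is trivial relative to $A'$. Therefore $h:=h_1h_2$ and its lift $h':=h_1'h_2'$ are isotopic relative to $A'$, and $h'(w)=-w$.

Let $\delta$ be the track of $w$ under an isotopy from $h$ to $h'$, perturbed to avoid $b_3$. Postcompose $h$ with an isotopy relative to $B'$ that drags $h(w)$ along $\delta$ to $-w$, and postcompose $h'$ with its lift. By (I1), the lift fixes $A'$ and $-w$. By (I2), the two resulting maps are isotopic relative to $A$. They form the required equivalence.
\end{proof}

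\begin{remark}
We do not know whether, for fixed $m\geq2$, the image in $\Md$ of an $m$-dimensional combinatorial class defined by critical orbit relations can have arbitrarily many components. Also, the set $A$ in each of our examples contains a repelling fixed point. Our methods do not decide whether $\V_B^A(f)$ is connected when $A$ is a union of superattracting cycles.
\end{remark}

\appendix
\section{Lifting twists}\label{app}

\noindent We record two standard computations for a branched covering $F:\P^1\to\P^1$. The second goes back to Birman and Wajnryb \cite{BW}.

\begin{lemma}\label{dehn}
Let $\gamma$ be a simple closed curve avoiding the critical values. Suppose that the components $\gamma_j$ of its preimage have degrees $d_j$, all dividing $N$. Then $T_\gamma^N$ lifts to $\prod_jT_{\gamma_j}^{N/d_j}$.
\end{lemma}

\begin{proof}
Near $\gamma_j$, the map $F$ has the form $(\vartheta,t)\mapsto(d_j\vartheta,t)$ on $\mathbb R/\mathbb Z\times[0,1]$. The map $(\vartheta,t)\mapsto(\vartheta+Nt,t)$ lifts to $(\vartheta,t)\mapsto(\vartheta+Nt/d_j,t)$. This lift is the identity on the boundary, and we extend it by the identity.
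\end{proof}

\begin{lemma}\label{half}
Let $e$ be an arc joining two critical values and containing no others, and let $D$ be a thin disk around it. Suppose that the monodromies around the endpoints, based on $e$, are transpositions sharing exactly one symbol. Then:
\begin{enumerate}
\item $F^{-1}(D)$ consists of one disk $D'$ of degree $3$, and of disks of degree $1$;
\item a lift $e'$ of $e$ joins the two critical points in $D'$;
\item the cube of the half twist $H_e$ has a lift supported in $F^{-1}(D)$, whose restriction to $D'$ is isotopic to $H_{e'}$ relative to $\partial D'$ and the two critical points.
\end{enumerate}
\end{lemma}

\begin{proof}
The two transpositions have one nontrivial orbit, of size $3$, and the corresponding component has Euler characteristic $3-2=1$. The preimage of $e$ in $D'$ is a path with three edges, whose interior vertices are the critical points. Its middle edge is $e'$.

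The half twist acts on the pair of monodromies by $(\tau,\tau')\mapsto(\tau\tau'\tau,\tau)$, and this operation has order $3$ on our pair. So $H_e^3$ has a lift which fixes the fiber over a point of $\partial D$. This lift fixes $F^{-1}(\partial D)$ pointwise, and extends by the identity. The mapping class group of a disk with two unordered marked points is infinite cyclic, generated by the half twist. So on $D'$ the lift is isotopic to $H_{e'}^r$ for some $r$. By Lemma~\ref{dehn}, $H_e^6=T_{\partial D}^3$ lifts on $D'$ to $T_{\partial D'}=H_{e'}^2$. Hence $r=1$.
\end{proof}

\end{document}
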